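\documentclass[11pt,oneside,reqno]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\mcl}[1]{\mathcal{#1}}
\newcommand{\op}[1]{\Vert#1\Vert_{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Sharp Gaussian Couplings for Log-concave Sums in Every Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
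\maketitle

\noindent{\bf Abstract:} Let $S_k$ be the partial sums of i.i.d.\ centered log-concave random vectors in $\R^d$ with arbitrary covariance matrix $\Sigma$. We couple $W=S_n/\sqrt n$ with $Z\sim N(0,\Sigma)$ so that
$\E N(W-Z)\leq C\sqrt{\log(2d)/n}\,\E N(Z)$
for all norms $N$ at once, where $C$ is universal. We also couple the whole path $(S_k)_{k\leq n}$ with a Gaussian random walk, and obtain a Koml\'os--Major--Tusn\'ady theorem that holds in every norm. For the Euclidean norm we remove the dimension altogether: the error along the path is of order $\sqrt{\tr(\Sigma)\log n}+\op{\Sigma}^{1/2}\log n$. In particular, every log-concave random walk in a Hilbert space admits a strong Gaussian approximation with error $O(\log n)$. Vectors with independent exponential coordinates show that each of the three bounds is optimal. The proofs start from a martingale representation along the Langevin diffusion and the recently proved Kannan--Lov\'asz--Simonovits conjecture. The new ingredient is an explicit coupling that corrects the quadratic variation of a martingale by a triangular matrix.

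\section{Introduction}

Let $X_1,X_2,\dots$ be i.i.d.\ centered random vectors in $\R^d$ whose covariance matrix $\Sigma$ has rank $r\geq1$. Let $Z,Z_1,Z_2,\dots$ be i.i.d.\ with law $N(0,\Sigma)$, and put
\[
S_k=\sum_{i=1}^kX_i,\qquad T_k=\sum_{i=1}^kZ_i,\qquad W=\frac{S_n}{\sqrt n}.
\]
Our subject is how close $W$ can be brought to $Z$, and the path $(S_k)$ to the path $(T_k)$, by realizing them on one probability space. We assume that the summands are log-concave.

\begin{definition}
A random vector in $\R^d$ is \textit{log-concave} if it has a density $e^{-V}$, with $V$ convex and possibly infinite, on the affine hull of its support. It is \textit{isotropic} if it has mean $0$ and covariance $I_d$. A random element of a separable Hilbert space is log-concave if all its finite-dimensional projections are.
\end{definition}

Fang and Koike \cite{FK} proved central limit theorems for such sums over rectangles, in Wasserstein distance and in the moderate deviation range. They derived all three from a coupling that satisfies, for all $u\in\R^d$ and $p\geq1$,
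\begin{equation}\label{eq:fk}
\|u\cdot(W-Z)\|_p\leq C|\Sigma^{1/2}u|\left(\sqrt{\varpi_r}\frac{p}{\sqrt n}+\text{terms of order }\frac1n\right).
\end{equation}
Here $\varpi_r$ is the largest Poincar\'e constant of an isotropic log-concave law on $\R^r$, and $C$ and $c$ stand throughout for positive universal constants. The Kannan--Lov\'asz--Simonovits (KLS) conjecture, that $\varpi_r$ is bounded, has since been proved by Bizeul, Klartag and Lehec \cite[Theorem 1.1]{BKL}, using a criterion of Song and Zhang; see also \cite{BK}. Thus there is a universal constant $\varpi$ such that
\begin{equation}\label{eq:kls}
\Var_\mu(f)\leq\varpi\int|\nabla f|^2d\mu
\end{equation}
for every isotropic log-concave $\mu$, in any dimension, and every locally Lipschitz $f\in L^2(\mu)$. The sharp rate over rectangles is now also known for summands that are not log-concave \cite{AL,CCKK}. What remains special to log-concavity is the coupling, and \eqref{eq:fk} leaves two questions open.

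The first is what happens for a general norm. A bound on projections suffices for the maximum norm and the Euclidean norm. For other norms it has to be combined with a union bound, and its sub-exponential growth in $p$ can then cost a power of the dimension. The second question is what happens along the path. In dimension one, Koml\'os, Major and Tusn\'ady \cite{KMT} (KMT) achieved the optimal error $O(\log n)$. The multivariate versions of Einmahl \cite{Ei} and Zaitsev \cite{Za} have constants that grow with $d$, polynomially in the case of \cite{Za}. The bounds designed for high or infinite dimension \cite{GZ,MS,FSWW} grow like a power of $n$.

We answer both questions. The first theorem concerns a single sum.

\begin{theorem}\label{thm:clt}
Suppose that $X_1$ is log-concave. For all $n\geq1$ and $p\geq1$ there is a coupling of $W$ and $Z$ such that, simultaneously for all seminorms $N$ on $\R^d$,
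\begin{equation}\label{eq:clt}
\|N(W-Z)\|_p\leq C\sqrt{\frac{p+\log r}{n}}\,\|N(Z)\|_p .
\end{equation}
\end{theorem}

For $N(x)=\max_j|x_j|/\sqrt{\Sigma_{jj}}$ and $p=\log(dn)$, the right hand side is at most $C\log(dn)/\sqrt n$. This is the estimate behind the theorem on rectangles in \cite{FK}. As an example beyond the reach of \eqref{eq:fk}, let the $X_i$ be isotropic log-concave $D\times D$ matrices and let $N$ be the spectral norm, so that $\E N(Z)\asymp\sqrt D$. A net argument uses \eqref{eq:fk} with $p\asymp D$ and gives at best $D/\sqrt n$, whereas \eqref{eq:clt} gives $\sqrt{D\log(2D)/n}$. The singular values of $W$ and $Z$ therefore agree up to $o(\sqrt D)$ once $n\gg\log D$, instead of $n\gg D$.

Taking $p=1$, we obtain for every seminorm
\begin{equation}\label{eq:means}
|\E N(W)-\E N(Z)|\leq C\sqrt{\frac{\log(2d)}{n}}\,\E N(Z).
\end{equation}
So $C\varepsilon^{-2}\log(2d)$ summands make any log-concave law look Gaussian, to relative accuracy $\varepsilon$, in the mean of every norm. The uniform law on a cube shows that order $\log d$ summands are needed. For $n=1$, \eqref{eq:means} is the inequality of Eldan and Lehec \cite{EL} combined with \eqref{eq:kls}. Comparisons of $\E N(X_1)$ with $\E N(Z)$ in the other direction, up to logarithmic factors, are given in \cite{BiKl}.

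Our second theorem is a KMT theorem in every norm. Write $\sigma_N=\sup_{|x|\leq1}N(\Sigma^{1/2}x)$.

\begin{theorem}\label{thm:kmt}
Suppose that $X_1$ is log-concave. For all $n\geq1$ and $p\geq1$ there is a coupling of $(X_i)_{i\leq n}$ and $(Z_i)_{i\leq n}$ such that, simultaneously for all seminorms $N$ on $\R^d$,
\begin{equation}\label{eq:kmt}
\Big\|\max_{k\leq n}N(S_k-T_k)\Big\|_p\leq C\sqrt{p+\log(rn)}\left(\E N(Z)+\sigma_N\sqrt{p+\log n}\right).
\end{equation}
\end{theorem}

For the maximum norm and unit variances, the error is of order $\log(dn)$. Thus one coupling controls all $n$ partial sums in all $d$ coordinates with the accuracy that \eqref{eq:fk} gives for the last sum alone.

The couplings in these two theorems do not depend on $N$, but they do depend on $p$. For projections and for the Euclidean norm we can do better: the dimension disappears, and a single coupling serves for all $p$ and all $n$.

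\begin{theorem}\label{thm:hilbert}
Let $X_1,X_2,\dots$ be i.i.d.\ centered log-concave random elements of a separable Hilbert space, with $\E|X_1|^2<\infty$ and covariance operator $\Sigma$. There is a coupling of the sequences $(X_i)$ and $(Z_i)$ such that
\begin{equation}\label{eq:proj}
\|u\cdot(S_n-T_n)\|_p\leq C|\Sigma^{1/2}u|\left(\sqrt{p\log(2n)}+p\right)
\end{equation}
for all $n\geq1$, $p\geq1$ and $u$. For all $n\geq1$ and $x\geq0$, with $\ell=\log(3n)+x$, it satisfies
\begin{equation}\label{eq:euclid}
P\left(\max_{k\leq n}|S_k-T_k|>C\left(\sqrt{\tr(\Sigma)\,\ell}+\op{\Sigma}^{1/2}\ell\right)\right)\leq e^{-x}.
\end{equation}
In particular, $\limsup_{n\to\infty}|S_n-T_n|/\log n\leq C\op{\Sigma}^{1/2}$ almost surely.
\end{theorem}

No condition is placed on the decay of the eigenvalues of $\Sigma$, in contrast with \cite{GZ}. Log-concavity cannot be replaced by a moment assumption here. Fang, Su, Wang and Wang \cite{FSWW} show that, even for summands of norm one in a Hilbert space, the Wasserstein distance between $W$ and $Z$ may tend to zero arbitrarily slowly. Under a fourth moment condition they obtain a dimension-free bound of order $n^{1/4}\log n$ along the path. For a single sum, Ruan \cite{Ru} obtains coordinatewise $L^2$ bounds under one coupling.

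All three theorems are sharp.

\begin{proposition}\label{prop:lower}
Let $X_1$ have independent coordinates $\sigma_j(e_j-1)$, where the $e_j$ are standard exponential. There is a universal constant $n_0$ such that the following hold for every coupling.
\begin{itemize}
\item[(a)] If $\sigma_j\equiv1$, $d\geq n_0$ and $\log d\leq n\leq\sqrt d$, then $\E\max_j|W_j-Z_j|\geq c\log d/\sqrt n$. Here $W_j$ and $Z_j$ are the coordinates of $W$ and $Z$.
\item[(b)] If $\sigma_j\equiv1$ and $n\geq n_0$, then $\E\max_{k\leq n}\max_j|(S_k-T_k)_j|\geq c\log(dn)$.
\item[(c)] If $n\geq n_0$, then $\E\max_{k\leq n}|S_k-T_k|^2\geq c\left(\tr(\Sigma)\log n+\op{\Sigma}\log^2n\right)$.
\end{itemize}
\end{proposition}

We now describe the method. Like \cite{EMZ} and \cite{FK}, we write each summand as a stochastic integral. We take the integral from the Langevin diffusion instead of stochastic localization, since its integrand is then bounded and, by \eqref{eq:kls}, decays exponentially in mean square. We regard the whole sample as one martingale in $\R^{nd}$. The difference between its quadratic variation and the mean of that variation is a symmetric matrix. We show that \textit{any} way of writing this matrix as $M+M^\top$ produces an explicit Gaussian coupling whose error is driven by $M$. Choosing $M$ triangular with respect to a dyadic decomposition of $\{1,\dots,n\}$ makes each scale contribute a bounded amount to a partial sum. The scales come from \cite{KMT}. However, there is no conditioning on block sums and no induction, unlike in \cite{KMT} and in Chatterjee's proof by Stein's method \cite{Ch}. This is what keeps the dimension out of the estimates.

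Section \ref{sec:coupling} states two coupling bounds for isotropic summands and deduces the theorems above. These bounds are proved in Section \ref{sec:proof}, and Proposition \ref{prop:lower} is proved in Section \ref{sec:lower}.

\paragraph{Notations.}
We write $|\cdot|$ for the Euclidean or Hilbert norm, $\|\cdot\|_p$ for the $L^p$ norm of a random variable and $\op{\cdot}$ for the operator norm. For symmetric matrices, $A\preceq B$ means that $B-A$ is positive semidefinite. The matrix-valued quadratic variation of a continuous martingale $Y$ is $[Y]$.

\section{Coupling bounds for isotropic summands}\label{sec:coupling}

In the next two theorems, $X_1,\dots,X_n$ are i.i.d.\ isotropic log-concave vectors in $\R^d$, and $Z,Z_1,\dots,Z_n$ are standard Gaussian.

\begin{theorem}\label{thm:norm}
Let $L\geq1\vee\log d$. There is a coupling of $(X_i)_{i\leq n}$ and $(Z_i)_{i\leq n}$ such that, for all seminorms $N$ and all $1\leq q\leq L$, the bound
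\begin{equation}\label{eq:norm}
\|N(S_k-T_k)\|_q\leq C\sqrt L\,\|N(Z)\|_q
\end{equation}
holds for $k=n$. If also $L\geq\log n$, it holds for every $k\leq n$.
\end{theorem}

\begin{theorem}\label{thm:dir}
There is a coupling of $(X_i)_{i\leq n}$ and $(Z_i)_{i\leq n}$ such that, for all $u\in\R^d$, $p\geq1$ and $k\leq n$,
\[
\|u\cdot(S_k-T_k)\|_p\leq C|u|\left(\sqrt{p\log(2n)}+p\right),\qquad
\|u\cdot(S_n-T_n)\|_p\leq C|u|p.
\]
\end{theorem}

The last inequality is \eqref{eq:fk} without the terms of order $1/n$.

We use two standard facts. The first is that, for a centered Gaussian vector $Z$ and a seminorm $N$,
\begin{equation}\label{eq:gauss}
c\left(\E N(Z)+\sigma_N\sqrt q\right)\leq\|N(Z)\|_q\leq C\left(\E N(Z)+\sigma_N\sqrt q\right),\qquad q\geq1;
\end{equation}
see \cite[Chapter 3]{LT}. The second is that, for a centered real variable $\xi$ and $a\geq1$, the conditions
\begin{equation}\label{eq:subexp}
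\|\xi\|_p\leq C(a\sqrt p+p)\ \text{ for all }p\geq1
\qquad\text{and}\qquad
\E e^{\lambda\xi}\leq e^{C\lambda^2a^2}\ \text{ for all }|\lambda|\leq c
\end{equation}
are equivalent up to the values of the constants. One direction follows by expanding the exponential and the other by Chernoff's bound.

\begin{proof}[Proof of Theorems \ref{thm:clt} and \ref{thm:kmt}]
The vector $X_1$ is a linear image of an isotropic log-concave vector in $\R^r$, and a seminorm composed with a linear map is a seminorm. We may therefore assume that $\Sigma=I_d$ and $r=d$. Theorem \ref{thm:clt} is the case $k=n$, $q=p$, $L=p+\log d$ of Theorem \ref{thm:norm}. For Theorem \ref{thm:kmt}, take $q=p+\log n$ and $L=q+\log d$. Then
\[
\Big\|\max_{k\leq n}N(S_k-T_k)\Big\|_p\leq n^{1/q}\max_{k\leq n}\|N(S_k-T_k)\|_q\leq C\sqrt L\,\|N(Z)\|_q ,
\]
and \eqref{eq:gauss} gives \eqref{eq:kmt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hilbert}]
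Suppose first that the space is finite-dimensional. As above we may take $\Sigma=I_d$ and $|u|=1$. Put $n_{-1}=0$ and $n_j=2^{2^j}$. Apply Theorem \ref{thm:dir} independently on the blocks $(n_{j-1},n_j]$, $j\geq0$. If $n\in(n_{m-1},n_m]$, then $u\cdot(S_n-T_n)$ is a sum of $m+1$ independent centered variables, and the $j$-th satisfies \eqref{eq:subexp} with $a^2=\log(2n_j)$. Since $\sum_{j\leq m}\log(2n_j)\leq C\log(2n)$, multiplying the Laplace transforms gives \eqref{eq:proj}.

In general, let $P_d$ be finite-rank orthogonal projections increasing to the identity, and couple $(P_dX_i)_i$ with $(P_dZ_i)_i$ in this way. The two marginal laws converge as $d\to\infty$, so the joint laws are tight in the product topology. Any limit point is a coupling of $(X_i)$ and $(Z_i)$, and it satisfies \eqref{eq:proj} by Fatou's lemma.

Let $g$ be a standard Gaussian vector in the range of $P_d$, independent of everything else, and let $k\leq n$. By \eqref{eq:proj} and \eqref{eq:gauss},
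\[
c\sqrt\ell\,\big\||P_d(S_k-T_k)|\big\|_\ell\leq\|g\cdot(S_k-T_k)\|_\ell
\leq C\ell\,\big\||\Sigma^{1/2}g|\big\|_\ell\leq C\ell\left(\sqrt{\tr(\Sigma)}+\sqrt{\ell\op{\Sigma}}\right).
\]
Let $d\to\infty$. Markov's inequality and a union bound over $k$ give \eqref{eq:euclid}. The last assertion follows by taking $x=2\log n$ and applying the Borel--Cantelli lemma.
\end{proof}

\section{Proof of Theorems \ref{thm:norm} and \ref{thm:dir}}\label{sec:proof}

Fix a time horizon $\tau\geq n+1$, which will tend to infinity. Let $\mu$ be the law of $\sqrt{1-1/\tau}\,X_1+Z/\sqrt\tau$, with $Z$ independent of $X_1$. This law is isotropic. Its density is $e^{-V}$, with $V$ smooth and $0\preceq\nabla^2V\preceq\tau I_d$.

\subsection{Martingale representation}

Let $(\xi_t)$ be the stationary solution of
\[
d\xi_t=-\varpi\nabla V(\xi_t)\,dt+\sqrt{2\varpi}\,dB_t,\qquad\xi_0\sim\mu .
\]
Put $F_s(x)=\E[\xi_s\mid\xi_0=x]$ and $b=2\varpi$. With $\nabla F_s$ the Jacobian matrix, define for $0<s\leq\tau$
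\[
\Gamma_s=\sqrt b\,\nabla F_s(\xi_{\tau-s}),\qquad H_s=\Gamma_s\Gamma_s^\top,\qquad\bar H_s=\E H_s,\qquad D_s=H_s-\bar H_s .
\]
Throughout, $s=\tau-t$ is the time that remains, so $\Gamma_s$ is known at time $\tau-s$.

\begin{lemma}\label{lem:rep}
We have $\xi_\tau-F_\tau(\xi_0)=\int_0^\tau\Gamma_{\tau-t}\,dB_t$ and $\E|F_\tau(\xi_0)|^2\leq de^{-2\tau}$. Moreover,
\begin{equation}\label{eq:H}
0\preceq H_s\preceq bI_d,\qquad\bar H_s\preceq be^{-2s}I_d,\qquad(1-e^{-2s})I_d\preceq\int_0^s\bar H_{s'}\,ds'\preceq I_d ,
\end{equation}
and
\begin{equation}\label{eq:D}
\op{D_s}\leq b,\qquad\E D_s^2\preceq b^2e^{-2s}I_d .
\end{equation}
\end{lemma}

\begin{proof}
Since $V$ is convex, the distance between two solutions driven by the same Brownian motion does not increase. Hence $F_s$ is $1$-Lipschitz and $H_s\preceq bI_d$. The function $F$ is a smooth solution of the backward Kolmogorov equation, so It\^o's formula for $F_{\tau-t}(\xi_t)$ gives the representation.

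For a unit vector $u$, the function $f_s=u\cdot F_s$ is the image of $x\mapsto u\cdot x$ under the semigroup of the diffusion. This semigroup is self-adjoint on $L^2(\mu)$ and has Dirichlet form $\varpi\int|\nabla f|^2d\mu$; see \cite[Chapters 3 and 4]{BGL}. Its spectral gap is at least $1$ by \eqref{eq:kls}. The spectral theorem gives
\[
\int f_s^2\,d\mu\leq e^{-2s},\qquad\int|\nabla f_s|^2d\mu\leq e^{-2s},\qquad
u^\top\bar H_su=b\int|\nabla f_s|^2d\mu=-\frac{d}{ds}\int f_s^2\,d\mu .
\]
These yield \eqref{eq:H} and the bound on $F_\tau(\xi_0)$. Finally, $-bI_d\preceq D_s\preceq bI_d$ and $\E D_s^2\preceq\E H_s^2\preceq b\bar H_s$.
\end{proof}

\begin{remark}
This lemma is the only use of \eqref{eq:kls}. The matrix $\varpi\int_0^\infty\nabla F_s\,ds$ is the Stein kernel of Courtade, Fathi and Pananjady \cite{CFP} that is used in \cite{FK}. It need not be symmetric, and the Poincar\'e inequality controls its action on a fixed vector from one side only. Our arguments need both sides, which is why we work with the symmetric matrices $H_s$.
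\end{remark}

\subsection{Correcting the quadratic variation}

A continuous martingale with deterministic terminal quadratic variation is Gaussian. It is a familiar device to reach this situation by adding noise at the end; see e.g.\ \cite{EL,Ro}. The next lemma reaches it by a continuous linear correction.

\begin{lemma}\label{lem:comp}
Let $(Y_t)_{t\leq\tau}$ be a continuous $(\mcl F_t)$-martingale in $\R^m$ with $Y_0=0$ and $d[Y]_t=\Lambda_t\,dt$, where $\Lambda$ is bounded. Let $M$ be a bounded progressively measurable matrix process with
\[
M_t+M_t^\top=\Lambda_t-\E\Lambda_t .
\]
Let $K_\tau$ be a positive definite matrix, put $K_t=K_\tau+\int_t^\tau\E\Lambda_{t'}\,dt'$, and let $G\sim N(0,K_\tau)$ be independent of $\mcl F_\tau$. Then there is a continuous process $\delta$ such that, for each $t$, $\delta_t$ has law $N(0,K_t)$ and is independent of $\mcl F_t$, and
\begin{equation}\label{eq:comp}
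Y_\tau+G-\delta_0=\int_0^\tau M_tK_t^{-1}\delta_t\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Put $\Omega_t=M_tK_t^{-1}$, and let $U$ solve $\dot U_t=-U_t\Omega_t$ with $U_0=I_m$. Both $U$ and $U^{-1}$ are adapted and bounded. Since $\Omega_tK_t+K_t\Omega_t^\top=\Lambda_t-\E\Lambda_t$, we have $\frac{d}{dt}(U_tK_tU_t^\top)=-U_t\Lambda_tU_t^\top$. That is,
\begin{equation}\label{eq:budget}
\int_t^\tau U_{t'}\Lambda_{t'}U_{t'}^\top\,dt'+U_\tau K_\tau U_\tau^\top=U_tK_tU_t^\top .
\end{equation}
Define
\[
\delta_t=U_t^{-1}\left(\int_t^\tau U_{t'}\,dY_{t'}+U_\tau G\right).
\]
Fix $t$ and $\theta\in\R^m$, and consider the martingale $\zeta_{t''}=\int_t^{t''}\theta^\top U_t^{-1}U_{t'}\,dY_{t'}$, $t''\geq t$. Its quadratic variation is bounded. Integrating out $G$ and using \eqref{eq:budget}, we get
\[
\E[e^{\mathrm i\theta\cdot\delta_t}\mid\mcl F_t]
=e^{-\theta^\top K_t\theta/2}\,\E[e^{\mathrm i\zeta_\tau+[\zeta]_\tau/2}\mid\mcl F_t]
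=e^{-\theta^\top K_t\theta/2}.
\]
This identifies the conditional law of $\delta_t$.

Next, write $\delta_t=U_t^{-1}\delta_0-U_t^{-1}\int_0^tU\,dY$ and note that $\frac{d}{dt}U_t^{-1}=\Omega_tU_t^{-1}$. Ordinary calculus for the first term and It\^o's product rule for the second give $\delta_\tau-\delta_0=\int_0^\tau\Omega_t\delta_t\,dt-Y_\tau$. Since $\delta_\tau=G$, this is \eqref{eq:comp}.
\end{proof}

\subsection{Triangular splitting}

Let $J=\lceil\log_2n\rceil$, and let $\mcl P_J$ be the partition of $\{1,\dots,n\}$ with a single block. Obtain $\mcl P_{j-1}$ by cutting each block of $\mcl P_j$ into two intervals whose lengths differ by at most one, and discarding empty intervals. The blocks of $\mcl P_j$ have lengths between $2^{j-1}$ and $2^j$, and $\mcl P_0$ consists of singletons.

Let $Q_j$ be the orthogonal projection of $\R^n$ that averages over the blocks of $\mcl P_j$, and put $Q_j=0$ for $j>J$. We also write $Q_j$ for $Q_j\otimes I_d$, acting on $(\R^d)^n=\R^n\otimes\R^d$. For a block diagonal matrix $\mathbf D=\diag(D^1,\dots,D^n)$ with symmetric $d\times d$ blocks and an integer $h\geq0$, define $M(\mathbf D,h)$ by
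\[
M(\mathbf D,h)^\top=\frac12\sum_{j\geq h}(Q_j+Q_{j+1})\,\mathbf D\,(Q_j-Q_{j+1}).
\]
Up to the treatment of the diagonal blocks, this is a triangular truncation in the Haar basis.

Fix $k\leq n$. Let $\mathbf 1_k\in\R^n$ be the indicator of $\{1,\dots,k\}$, and let $I_j$ be the block of $\mcl P_j$ that contains $k$.

\begin{lemma}\label{lem:tri}
Let $u\in\R^d$ and $v=\mathbf 1_k\otimes u$.
\begin{itemize}
\item[(i)] $M(\mathbf D,h)+M(\mathbf D,h)^\top=Q_h\mathbf DQ_h$.
\item[(ii)] If $h\leq h'\leq J$ and $k$ is the last element of $I_{h'}$, then $M(\mathbf D,h)^\top v=M(\mathbf D,h')^\top v$.
\item[(iii)] Let $h\leq J$. Put $A_h=I_h$, and $A_j=I_j\setminus I_{j-1}$ for $h<j\leq J$. These sets are disjoint, $|A_j|\leq2^j$, and
\[
|M(\mathbf D,h)^\top v|^2\leq C\sum_{j=h}^J|\Delta_ju|^2,\qquad\text{where}\quad\Delta_j=2^{-j/2}\sum_{i\in A_j}D^i .
\]
\end{itemize}
\end{lemma}

\begin{proof}
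The $j$-th term of $M(\mathbf D,h)^\top$ and its transpose add up to $Q_j\mathbf DQ_j-Q_{j+1}\mathbf DQ_{j+1}$. The sum telescopes, which gives (i). In (ii) we have $Q_jv=v$ for all $j\leq h'$, so the terms with $j<h'$ vanish.

For (iii), put $I_{J+1}=I_J$ and $A_{J+1}=\emptyset$, and write $D(I)=\sum_{i\in I}D^i$. The vector $(Q_j-Q_{j+1})v$ vanishes outside $I_{j+1}$. On each of $I_j$ and $A_{j+1}$ it is constant, equal to $u$ times a number in $[-1,1]$. Hence $y_j=\frac12(Q_j+Q_{j+1})\mathbf D(Q_j-Q_{j+1})v$ vanishes outside $I_{j+1}$, and each of its $\R^d$-valued entries has length at most $2^{1-j/2}\alpha_j$, where
\[
\alpha_j=2^{-j/2}\big(|D(I_j)u|+|D(A_{j+1})u|\big).
\]
For $j\leq l$ this gives $|y_j\cdot y_l|\leq8\cdot2^{-(l-j)/2}\alpha_j\alpha_l$, and therefore $|\sum_jy_j|^2\leq C\sum_j\alpha_j^2$. Since $D(I_j)=\sum_{l=h}^jD(A_l)$, we have
\[
\alpha_j\leq\sum_{l=h}^{(j+1)\wedge J}2^{(l-j)/2}|\Delta_lu| .
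\]
Young's convolution inequality completes the proof.
\end{proof}

\subsection{The coupling}\label{sec:construction}

Take independent copies $(\xi^i,B^i)$, $i\leq n$, of $(\xi,B)$, with their joint filtration $(\mcl F_t)$ and the associated matrices $\Gamma^i_s,H^i_s,D^i_s$. Put $\mathbf B=(B^i)_i$, $\boldsymbol\Gamma_s=\diag(\Gamma^i_s)_i$ and $\mathbf D_s=\diag(D_s^i)_i$. Let
\[
\mathbf X=\big(\xi^i_\tau-F_\tau(\xi_0^i)\big)_{i\leq n}=\int_0^\tau\boldsymbol\Gamma_{\tau-t}\,d\mathbf B_t .
\]
The construction depends on a nondecreasing function $h:[0,\infty)\to\{0,1,2,\dots\}$. Its role is to discard the scales below $h(s)$ when the remaining time is $s$. Define
\begin{align*}
Y_t&=\int_0^tQ_{h(\tau-t')}\boldsymbol\Gamma_{\tau-t'}\,d\mathbf B_{t'},\qquad\qquad M_{\tau-s}=M(\mathbf D_s,h(s)),\\
K_{\tau-s}&=\frac1\tau I_{nd}+\int_0^\tau(I_n-Q_{h(s')})\otimes\bar H_{s'}\,ds'+\int_0^sQ_{h(s')}\otimes\bar H_{s'}\,ds' .
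\end{align*}
By Lemma \ref{lem:tri}(i), these objects satisfy the hypotheses of Lemma \ref{lem:comp}. By \eqref{eq:H},
\[
K_{\tau-s}\succeq\kappa(s)^{-2}I_{nd},\qquad\text{where}\quad\kappa(s)=(1-e^{-2s})^{-1/2},
\]
and $K_0=\tau^{-1}I_{nd}+I_n\otimes\int_0^\tau\bar H_s\,ds$ tends to $I_{nd}$ as $\tau\to\infty$. We set $\mathbf Z=\delta_0\sim N(0,K_0)$.

As $\tau\to\infty$, the laws of $\mathbf X$ and $\mathbf Z$ converge to those of $(X_i)_{i\leq n}$ and $(Z_i)_{i\leq n}$. So a subsequence of the joint laws converges to a coupling of these two samples. By Fatou's lemma, moment bounds that are uniform in $\tau$ hold for this coupling.

It therefore suffices to estimate the sum $\mcl E_k\in\R^d$ of the first $k$ entries of $\mathbf X-\mathbf Z$. Put $\phi(s)=(I_n-Q_{h(s)})\mathbf 1_k$. Writing $\mathbf X-\mathbf Z=(\mathbf X-Y_\tau)-G+(Y_\tau+G-\delta_0)$ and using \eqref{eq:comp}, we obtain
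\begin{equation}\label{eq:error}
\mcl E_k=\mcl M_\tau-G_k+\int_0^\tau\chi_s\,ds .
\end{equation}
The three terms are as follows.
\begin{itemize}
\item $\mcl M_t=\sum_i\int_0^t\phi_i(\tau-t')\Gamma^i_{\tau-t'}\,dB^i_{t'}$ is a martingale in $\R^d$.
\item $G_k$ is centered Gaussian with covariance $(k/\tau)I_d+\int_0^\tau|\phi(s)|^2\bar H_s\,ds$.
\item Conditionally on $\mcl F_{\tau-s}$, the vector $\chi_s$ is centered Gaussian, and
\begin{equation}\label{eq:chi}
\Var(u\cdot\chi_s\mid\mcl F_{\tau-s})\leq\kappa(s)^2\,|M(\mathbf D_s,h(s))^\top(\mathbf 1_k\otimes u)|^2 .
\end{equation}
\end{itemize}

\subsection{Proof of Theorem \ref{thm:norm}}

We use the Ahlswede--Winter inequality \cite{AW,Tr}: for independent bounded symmetric $d\times d$ random matrices $\Phi_i$,
\begin{equation}\label{eq:aw}
\E\tr\exp\Big(\sum_i\Phi_i\Big)\leq d\prod_i\op{\E e^{\Phi_i}} .
\end{equation}
We also use the following consequence of Jensen's inequality. If a centered Gaussian vector $\chi$ has covariance at most $a^2I_d$, then $\|N(\chi)\|_q\leq a\|N(Z)\|_q$.

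Two matrix estimates are needed. The first dominates an integral by a matrix whose exponential has an explicit mean.

\begin{lemma}\label{lem:log}
Let $s\mapsto P_s$ be measurable and compactly supported in $[0,\infty)$, with $0\preceq P_s\preceq bI_d$. Put $\Theta=\int_0^\infty e^{s/2}P_s\,ds$. Then $\int_0^\infty P_s\,ds\preceq2(2+b)\log(I_d+\Theta)$.
\end{lemma}

\begin{proof}
For integers $l\geq0$ put $R_l=\int_l^{l+1}P_s\,ds$. Then $0\preceq R_l\preceq bI_d$ and $\Theta\succeq e^{l/2}R_l$. The function $x\mapsto x/(\lambda+x)$ is operator monotone. So for $e^{l/2}\leq\lambda\leq e^{(l+1)/2}$,
\[
\Theta(\lambda I_d+\Theta)^{-1}\succeq R_l(\lambda e^{-l/2}I_d+R_l)^{-1}\succeq\frac{R_l}{2+b}.
\]
Insert this into $\log(I_d+\Theta)=\int_1^\infty\Theta(\lambda I_d+\Theta)^{-1}\,d\lambda/\lambda$ and sum over $l$.
\end{proof}

The second estimate shows that the number of scales and $\log d$ enter additively. Its proof uses Buchholz's bound on pairings \cite{Bu}.

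\begin{lemma}\label{lem:wick}
Let $\mcl A$ be a family of at most $4L$ disjoint finite index sets, where $L\geq1\vee\log d$. Let $\Psi_i$ be independent centered symmetric $d\times d$ random matrices with $\op{\Psi_i}^2\leq1/L$ and $\sum_{i\in A}\op{\E\Psi_i^2}\leq1$ for each $A\in\mcl A$. Then
\[
\bigg\|\,\Big\Vert\sum_{A\in\mcl A}\Big(\sum_{i\in A}\Psi_i\Big)^2\Big\Vert_{op}^{1/2}\bigg\|_L\leq C\sqrt L .
\]
\end{lemma}

\begin{proof}
Put $m=\lceil L\rceil$ and $w=\max_{A\in\mcl A}\op{\sum_{i\in A}\Psi_i^2}$. Since $e^{L\Psi_i^2}\preceq I_d+2L\Psi_i^2$, inequality \eqref{eq:aw} gives $\E e^{Lw}\leq4Lde^{2L}\leq e^{CL}$. Hence $\|w\|_m\leq C$.

The random variable in the statement is the operator norm of the block column $(\sum_{i\in A}\Psi_i)_{A\in\mcl A}$, so it is a norm of a sum of independent centered terms. By symmetrization and Jensen's inequality, its $L^{2m}$ norm is at most $\sqrt{2\pi}$ times that of the same expression with $g_i\Psi_i$ in place of $\Psi_i$. Here the $g_i$ are independent standard normal variables. Condition on the $\Psi_i$ and expand
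\[
\E_g\tr\bigg(\sum_{A\in\mcl A}\Big(\sum_{i\in A}g_i\Psi_i\Big)^2\bigg)^m
\]
by Wick's formula. We get one term for each choice of $A_1,\dots,A_m\in\mcl A$ and each pairing of the $2m$ factors that joins only factors carrying the same set. This term is the trace of $\sum\Psi_{i_1}\cdots\Psi_{i_{2m}}$, where the two indices of each pair are equal and run over the set $A$ of that pair.

Attach an auxiliary tensor factor $\R^A$ to each pair. The last sum is then a product of $2m$ operators. Each of them is the block column $(\Psi_i)_{i\in A}$ or its transpose, tensored with an identity, and so has norm at most $w^{1/2}$. Thus each term is at most $dw^m$ in absolute value.

The number of terms is the value of the same expansion for scalars, namely $\E(\sum_{A\in\mcl A}g_A^2)^m\leq(|\mcl A|+2m)^m$, with independent standard normal $g_A$. The norm we want is therefore at most $Cd^{1/(2m)}\sqrt{|\mcl A|+2m}\,\|w\|_m^{1/2}\leq C\sqrt L$.
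\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
Let $h(s)$ be the least integer with $2^{h(s)}\geq Le^s$. We have $|\phi_i(s)|\leq1$, and $\phi(s)$ has at most $2^{h(s)}$ nonzero entries. Hence
\begin{equation}\label{eq:phi}
|\phi(s)|^2\leq2Le^s .
\end{equation}
We bound the three terms of \eqref{eq:error} in turn.

\medskip\noindent\textbf{Step 1.} By \eqref{eq:H} and \eqref{eq:phi}, the covariance of $G_k$ is at most $CLI_d$. Hence $\|N(G_k)\|_q\leq C\sqrt L\|N(Z)\|_q$.

\medskip\noindent\textbf{Step 2.} We have $[\mcl M]_\tau=\sum_i\int_0^\tau\phi_i(s)^2H_s^i\,ds$. By Lemma \ref{lem:log},
\[
[\mcl M]_\tau\preceq C\sum_i\log(I_d+\Theta_i),\qquad\text{where}\quad\Theta_i=\int_0^\tau e^{s/2}\phi_i(s)^2H^i_s\,ds .
\]
The $\Theta_i$ are independent. By \eqref{eq:H} and \eqref{eq:phi}, $\sum_i\op{\E\Theta_i}\leq\int_0^\infty2bLe^{-s/2}ds=4bL$. Now \eqref{eq:aw} gives
\[
\E\exp\big(c\op{[\mcl M]_\tau}\big)\leq d\prod_i\big(1+\op{\E\Theta_i}\big)\leq e^{CL}.
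\]
So there is a universal constant $C_1$ such that, with $\rho_m=C_1mL$, we have $P(\op{[\mcl M]_\tau}\geq\rho_m)\leq e^{-mL}$ for all integers $m\geq0$.

We pass from this to the norm as in \cite{EL}. Let $\mcl M^m$ be $\mcl M$ stopped when $\op{[\mcl M]_t}$ reaches $\rho_{m+1}$. If $Z'$ is an independent standard Gaussian vector, then
\[
\mcl M^m_\tau+\big(\rho_{m+1}I_d-[\mcl M^m]_\tau\big)^{1/2}Z'\sim N(0,\rho_{m+1}I_d),
\]
by the computation with characteristic functions in Lemma \ref{lem:comp}. Jensen's inequality gives $\|N(\mcl M^m_\tau)\|_{2q}\leq\sqrt{\rho_{m+1}}\|N(Z)\|_{2q}$. On the event $\{\rho_m\leq\op{[\mcl M]_\tau}<\rho_{m+1}\}$ we have $\mcl M_\tau=\mcl M_\tau^m$. By the Cauchy--Schwarz inequality, $q\leq L$ and \eqref{eq:gauss},
\[
\|N(\mcl M_\tau)\|_q\leq\sum_{m\geq0}\sqrt{\rho_{m+1}}\,\|N(Z)\|_{2q}\,e^{-mL/(2q)}\leq C\sqrt L\,\|N(Z)\|_q .
\]

\medskip\noindent\textbf{Step 3.} If $h(s)>J$, then $\chi_s=0$. Otherwise put $h'=J$ if $k=n$, and $h'=h(s)$ if $k<n$. In the second case we are assuming $L\geq\log n$, so in both cases $J-h'+1\leq4L$. By \eqref{eq:chi} and Lemma \ref{lem:tri}(ii),(iii), the conditional covariance of $\chi_s$ is at most $a_s^2I_d$, where
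\[
a_s=C\kappa(s)\Big\Vert\sum_{j=h'}^J\Delta_j^2\Big\Vert_{op}^{1/2},\qquad\Delta_j=2^{-j/2}\sum_{i\in A_j}D_s^i ,
\]
and the sets $A_j$ start from level $h'$. For $i\in A_j$ put $\Psi_i=b^{-1}e^{s/2}2^{-j/2}D^i_s$. Since $2^j\geq Le^s$, \eqref{eq:D} gives $\op{\Psi_i}^2\leq1/L$ and $\op{\E\Psi_i^2}\leq2^{-j}$. Lemma \ref{lem:wick} now yields $\|a_s\|_L\leq C\kappa(s)e^{-s/2}\sqrt L$. Conditioning on $\mcl F_{\tau-s}$ and using Minkowski's inequality, we conclude that
\[
\Big\|N\Big(\int_0^\tau\chi_s\,ds\Big)\Big\|_q\leq\|N(Z)\|_q\int_0^\tau\|a_s\|_q\,ds\leq C\sqrt L\,\|N(Z)\|_q .
\]

The three steps bound $\|N(\mcl E_k)\|_q$ uniformly in $\tau$, and the coupling does not depend on $N$, $q$ or $k$. Letting $\tau\to\infty$ proves \eqref{eq:norm}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dir}}

To get one coupling for all $p$, we discard no scale and take $h\equiv0$. Minkowski's inequality in $s$ would now lose a logarithmic factor. We replace it by the following lemma, which lets us integrate in time before taking moments.

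\begin{lemma}\label{lem:holder}
Let $(a_t)_{t\leq\tau}$ be nonnegative and progressively measurable, with $\Xi=\int_0^\tau a_t\,dt$ bounded. Let $(\psi_t)$ be a measurable real process such that, given $\mcl F_t$, $\psi_t$ is centered Gaussian with variance at most $a_t^2$. Then $\|\int_0^\tau\psi_t\,dt\|_p\leq2\sqrt{2p}\,\|\Xi\|_{2p}$ for all $p\geq1$.
\end{lemma}

\begin{proof}
Write $\psi_t=a_tg_t$, where $\E[|g_t|^{2p}\mid\mcl F_t]\leq(2p)^p$, and put $\Xi_t=\int_0^ta_{t'}\,dt'$. Since $\int_0^\tau a_t\Xi_t^{-1/2}dt=2\Xi^{1/2}$, H\"older's inequality gives
\[
\Big(\int_0^\tau a_t|g_t|\,dt\Big)^p\leq(2\Xi^{1/2})^{p-1/2}\Big(\int_0^\tau a_t\Xi_t^{p-1/2}|g_t|^{2p}\,dt\Big)^{1/2}.
\]
The factor $a_t\Xi_t^{p-1/2}$ is $\mcl F_t$-measurable. By the Cauchy--Schwarz inequality, the mean of the right hand side is at most
\[
2^p\big(\E\,\Xi^{p-1/2}\big)^{1/2}\big((2p)^p\,\E\,\Xi^{p+1/2}\big)^{1/2}\leq2^p(2p)^{p/2}\|\Xi\|_{2p}^p .\qedhere
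\]
\end{proof}

We also use Talagrand's inequality \cite{Ta} in the form of \cite[Proposition 3.1]{GLZ}. Let $\eta_i$ be independent centered elements of a separable Banach space $\mathbb B$, with $\|\eta_i\|_{\mathbb B}\leq\beta$. Suppose that $\sum_i\E f(\eta_i)^2\leq\sigma^2$ for all $f$ in the unit ball of the dual space. Then, for $q\geq1$,
\begin{equation}\label{eq:tal}
\Big\|\,\big\|\textstyle\sum_i\eta_i\big\|_{\mathbb B}\Big\|_q\leq C\Big(\E\big\|\textstyle\sum_i\eta_i\big\|_{\mathbb B}+\sigma\sqrt q+\beta q\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:dir}]
Let $|u|=1$ and $p\geq2$. Suppose first that $k$ is the last element of a block of $\mcl P_{h'}$, where $h'\leq J$ and $2^{h'}\geq p$. We claim that
\begin{equation}\label{eq:claim}
\|u\cdot\mcl E_k\|_p\leq C\left(\sqrt{p(J-h'+1)}+p\right).
\end{equation}

\medskip\noindent\textbf{Step 1.} Since $h\equiv0$, we have $\phi=0$. So $\mcl M=0$ and $\|u\cdot G_k\|_p\leq\sqrt p$. Let $A_j$, $h'\leq j\leq J$, be the sets of Lemma \ref{lem:tri}(iii), starting from level $h'$. Let $\mathbb B$ be the space of integrable functions from $[0,\tau]$ to the Euclidean space $\bigoplus_{j=h'}^J\R^d$. For $i\in A_j$, let $\eta_i\in\mathbb B$ have $j$-th component $s\mapsto2^{-j/2}\kappa(s)D^i_su$, and let its other components be zero. The $\eta_i$ are independent and centered. By \eqref{eq:chi} and Lemmas \ref{lem:tri} and \ref{lem:holder}, the claim follows once we show that
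\begin{equation}\label{eq:aim}
\Big\|\,\big\|\textstyle\sum_i\eta_i\big\|_{\mathbb B}\Big\|_{2p}\leq C\left(\sqrt{J-h'+1}+\sqrt p\right).
\end{equation}

\medskip\noindent\textbf{Step 2.} By \eqref{eq:D}, $\||D_su|\|_q\leq be^{-2s/q}$ for $q\geq2$. This has three consequences. First,
\[
\E\big\|\textstyle\sum_i\eta_i\big\|_{\mathbb B}\leq\displaystyle\sqrt{J-h'+1}\int_0^\infty b\kappa(s)e^{-s}ds\leq C\sqrt{J-h'+1}.
\]
Second, an element $f$ of the dual unit ball is given by functions $f_j$ with $\sum_j|f_j(s)|^2\leq1$ for almost every $s$. By the inequalities of Minkowski and Cauchy--Schwarz,
\[
\sum_i\E f(\eta_i)^2\leq\sum_j\Big(\int_0^\tau|f_j(s)|\,b\kappa(s)e^{-s}ds\Big)^2\leq\Big(\int_0^\infty b\kappa(s)e^{-s}ds\Big)^2\leq C .
\]
Third, $\zeta_i=\int_0^\tau\kappa(s)|D^i_su|\,ds$ satisfies $\|\zeta_i\|_q\leq Cq$ for all $q\geq2$. Hence $\E e^{2c\zeta_i}\leq2$ for some universal $c>0$.

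\medskip\noindent\textbf{Step 3.} For $i\in A_j$ we have $\|\eta_i\|_{\mathbb B}=2^{-j/2}\zeta_i$. Let $\iota_i$ be the indicator of $\{\zeta_i>\sqrt{2^j/p}\}$, and put $R=\sum_i\zeta_i\iota_i$. Since $2^j\geq p$, we have $\sum_i\iota_i\|\eta_i\|_{\mathbb B}\leq R/\sqrt p$. By independence,
\[
\log\E e^{cR}\leq\sum_i\E[e^{c\zeta_i}\iota_i]\leq2\sum_{j\geq h'}2^je^{-c\sqrt{2^j/p}}\leq Cp ,
\]
so $\|R\|_{2p}\leq Cp$.

Put $\eta_i'=(1-\iota_i)\eta_i-\E[(1-\iota_i)\eta_i]$. Then $\|\eta_i'\|_{\mathbb B}\leq2/\sqrt p$ and $\E f(\eta_i')^2\leq\E f(\eta_i)^2$. Moreover,
\[
\big\|\textstyle\sum_i(\eta_i-\eta_i')\big\|_{\mathbb B}\leq(R+\E R)/\sqrt p ,
\]
and the right hand side has $L^{2p}$ norm at most $C\sqrt p$. Applying \eqref{eq:tal} to the $\eta_i'$ with $q=2p$ gives \eqref{eq:aim}, and with it \eqref{eq:claim}.

\medskip\noindent\textbf{Step 4.} Let $\tau\to\infty$ as in Section \ref{sec:construction}. Then \eqref{eq:claim} holds for $S_k-T_k$, under a coupling that does not depend on $u$, $p$ or $k$. By Borell's lemma, $\|u\cdot X_1\|_q\leq Cq$ for all $q\geq1$. So \eqref{eq:subexp} and the triangle inequality give, under any coupling,
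\begin{equation}\label{eq:trivial}
\Big\|\sum_{i\in I}u\cdot(X_i-Z_i)\Big\|_p\leq Cp\qquad\text{whenever }|I|\leq2p .
\end{equation}
This settles the case $n\leq p$. If $n>p$, then \eqref{eq:claim} with $h'=J$ gives the bound for $k=n$. For general $k$, let $h'$ be the least integer with $2^{h'}\geq p$. Let $k'\leq k$ be the largest right endpoint of a block of $\mcl P_{h'}$, or $k'=0$ if there is none. Then $k-k'<2p$. Apply \eqref{eq:claim} to $k'$ and \eqref{eq:trivial} to $I=(k',k]$.
\end{proof}

\section{Proof of Proposition \ref{prop:lower}}\label{sec:lower}

(a) Put $\beta=\frac14\sqrt{\log d}$. The function $f(x)=\beta^{-1}\log\sum_je^{\beta x_j}$ is $1$-Lipschitz for the maximum norm, so it suffices to bound $\E f(W)-\E f(Z)$ from below. By Jensen's inequality, $\beta\E f(Z)\leq\log d+\beta^2/2$.

The cumulant generating function of $W_1$ is $\varphi(t)=\sum_{m\geq2}t^mn^{1-m/2}/m$. Since $n\geq\log d$,
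\[
\varphi(\beta)\geq\frac{\beta^2}{2}+\frac{\beta^3}{3\sqrt n},\qquad\varphi(2\beta)\leq4\beta^2=\frac14\log d .
\]
Thus $Y=d^{-1}\sum_je^{\beta W_j-\varphi(\beta)}$ has mean $1$ and variance at most $d^{-3/4}$. On $\{Y\geq1/2\}$ we have $|\log Y|\leq2|Y-1|$. The complementary event has probability at most $4d^{-3/4}$, and on it we use $\log Y\geq\beta d^{-1}\sum_jW_j-\varphi(\beta)$. The Cauchy--Schwarz inequality gives $\E\log Y\geq-Cd^{-3/8}\log d$. Since $\beta f(W)=\log d+\varphi(\beta)+\log Y$,
\[
\E f(W)-\E f(Z)\geq\frac{\log d}{48\sqrt n}-Cd^{-3/8}\sqrt{\log d}.
\]
For $n\leq\sqrt d$ and large $d$, the first term dominates.

\medskip\noindent(b) The largest of the $nd$ coordinates of $X_1,\dots,X_n$ has mean at least $\log(nd)-1$. For $Z_1,\dots,Z_n$ the corresponding mean is at most $\sqrt{2\log(nd)}$. The claim follows because $X_i-Z_i=(S_i-T_i)-(S_{i-1}-T_{i-1})$.

\medskip\noindent(c) Part (b), applied to a coordinate of largest variance, gives the term $\op{\Sigma}\log^2n$. For the other term we bound the maximum over $k$ from below by the average and sum over coordinates. It is then enough to show, for $d=1$ and $\sigma_1=1$, that
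\begin{equation}\label{eq:avg}
\sum_{k\leq n}\E(S_k-T_k)^2\geq cn\log n .
\end{equation}

Let $I=(lm,(l+1)m]$ be contained in $\{1,\dots,n\}$, where $m\geq2$ is a power of two and $l\geq0$ is an integer. Let $H_I$ equal $-1$ on the left half of $I$, $1$ on the right half, and $0$ elsewhere. Then $\sum_kH_I(k)(S_k-T_k)=U-U'$, where
\[
U=\sum_{i\in I}\lambda_iX_i,\qquad U'=\sum_{i\in I}\lambda_iZ_i,\qquad\lambda_{lm+j}=\min(j-1,m-j+1).
\]
We have $\E U^3=2\sum_i\lambda_i^3\geq cm^4$ and $\E U'^3=0$, while $\|U\|_4^2+\|U'\|_4^2\leq C\sum_i\lambda_i^2\leq Cm^3$. Hence
\[
cm^4\leq\E[(U-U')(U^2+UU'+U'^2)]\leq Cm^3\|U-U'\|_2 ,
\]
so $\E(U-U')^2\geq cm^2$.

The vectors $H_I/\sqrt{|I|}$ are orthonormal, and there are $\lfloor n/m\rfloor$ of them for each $m$. By Bessel's inequality, each of the $\lfloor\log_2n\rfloor$ values of $m$ contributes at least $cn$ to the left hand side of \eqref{eq:avg}. This proves \eqref{eq:avg}.\qed

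\end{document}
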